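\documentclass[a4paper, 11pt]{amsart}
\usepackage{a4wide,amssymb}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The torus $(\mathbb C^*)^3$ contains a Fatou--Bieberbach domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 3$ we construct an injective holomorphic map $\C^n\to\C^n$ which omits all $n$ coordinate hyperplanes. This answers, in every dimension greater than two, a question which Rosay and Rudin asked for $\C^2$. More generally, $\C^n$ embeds as an open subset of $\C^n/\Gamma$ for every discrete subgroup $\Gamma$ of rank at most $2n-3$. We also show that the complement of the closed unit ball in $(\C^*)^n$ is a union of Fatou--Bieberbach domains. The proofs use a Fatou--Bieberbach domain whose difference set has almost quadratic volume growth.
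\end{abstract}

\maketitle

\section{Introduction}

Fatou and Bieberbach discovered that for $n\geq 2$ the space $\C^n$ is biholomorphic to proper subdomains of itself. Such domains give the strongest form of dominability that a complex manifold can have.

\begin{definition}
A \emph{Fatou--Bieberbach domain} in a complex manifold $X$ of dimension $n$ is the image of an injective holomorphic map $\C^n\to X$.
\end{definition}

\begin{definition}
The manifold $X$ is \emph{strongly dominable} if each of its points is the image of $0$ under a holomorphic map $\C^n\to X$ which has rank $n$ at $0$. It is an \emph{Oka manifold} if holomorphic maps to $X$ from neighborhoods of compact convex sets $K\subset\C^m$ are always uniform limits on $K$ of entire maps $\C^m\to X$.
\end{definition}

Andrist and Wold \cite{AW} showed that for $n\geq3$ the complement $\C^n\setminus\overline{\B^n}$ of the closed unit ball is not subelliptic, although it is a union of Fatou--Bieberbach domains. Kusakabe \cite{Kusakabe} later proved that it is Oka, and Forstneri\v c and Wold \cite{FW} derived this from holomorphic families of Fatou--Bieberbach domains. By a recent theorem of An, Du, Guo, Wang and Xie \cite[Theorem 1.4]{ADGWX}, a complex manifold is Oka if and only if it is strongly dominable. It is much less clear when the dominating maps can be chosen injective. The main sufficient condition is due to Varolin \cite{Varolin1,Varolin2}.

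\begin{definition}
A Stein manifold has the \emph{density property} if its complete holomorphic vector fields generate a dense subalgebra of the Lie algebra of all holomorphic vector fields.
\end{definition}

The classes mentioned so far are related as follows:
\[
\text{density property}\subseteq\text{union of Fatou--Bieberbach domains}\subseteq\text{strongly dominable}=\text{Oka}.
\]

The basic test case is the torus $(\C^*)^n$, the complement of the $n$ coordinate hyperplanes in $\C^n$. Nishimura \cite{Nishimura} found a Fatou--Bieberbach domain in $\C^2$ which omits a line, and Rosay and Rudin \cite{RR} asked in 1988 whether two intersecting lines can be omitted. In $\C^n$ one can omit $n-1$ coordinate hyperplanes, because $\C\times(\C^*)^{n-1}$ has the density property \cite{Varolin1}. No nondegenerate entire map to $\C^n$ omits $n+1$ affine hyperplanes \cite{Green}. To our knowledge, the remaining case of $n$ coordinate hyperplanes has not been decided for any $n\geq2$. The usual construction, as a basin of attraction of an automorphism, is not available there. All known automorphisms of $(\C^*)^n$ preserve the form
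\[
\omega=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}
\]
up to sign, and the density property of $(\C^*)^n$ is a well-known open problem; see \cite{AFRW,FK}.

\begin{theorem}\label{main}
For $n\geq 3$ there is an injective holomorphic map $F:\C^n\to(\C^*)^n$. It can be chosen so that $F^*\omega=dz_1\wedge\dots\wedge dz_n$.
\end{theorem}

For $n\geq3$ the largest number of affine hyperplanes that a Fatou--Bieberbach domain in $\C^n$ can omit is therefore exactly $n$. The restriction of $F$ to $(\C^*)^n$ is an injective holomorphic self-map of the torus which is not surjective and does not preserve $\omega$ up to sign. Moreover, Kaliman and Kutzschebauch \cite[Theorem 3]{KK} proved the density property for all connected linear algebraic groups other than $\C$ and the tori. Hence every connected complex linear algebraic group of dimension at least three is a union of Fatou--Bieberbach domains.

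Theorem \ref{main} is a special case of a result on abelian complex Lie groups. We write $|z|$ for the maximum norm on $\C^n$, and for $v\neq0$ and $\delta>0$ we consider the conical neighborhood
\[
W(v,\delta)=\{z\in\C^n:\dist(z,\C v)<\delta(1+|z|)\}
\]
of the line $\C v$.

\begin{theorem}\label{lattice}
Let $n\geq3$ and let $\Gamma\subset\C^n$ be a discrete subgroup of rank at most $2n-3$. For every $v\in\C^n\setminus\{0\}$ and $\delta>0$ there is an injective holomorphic map $\Phi:\C^n\to W(v,\delta)$, with $\Phi(0)=0$ and Jacobian determinant one, such that the translates $\Phi(\C^n)+\lambda$, $\lambda\in\Gamma$, are pairwise disjoint. In particular, $\C^n/\Gamma$ is a union of Fatou--Bieberbach domains.
\end{theorem}

This applies, for instance, to all semi-abelian varieties whose toric part has dimension at least three. Some bound on the rank is necessary. A Fatou--Bieberbach domain in $\C^n$ has infinite volume, so it cannot inject into a compact torus.

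The freedom in the choice of $v$ and $\delta$ lets us avoid the ball along with the hyperplanes.

\begin{corollary}\label{ball}
Let $n\geq3$ and let $Z\subset(\C^*)^n$ be a closed algebraic subset of codimension at least two, possibly empty. Then
\[
(\C^*)^n\setminus Z\qquad\text{and}\qquad(\C^*)^n\setminus(\overline{\B^n}\cup Z)
\]
are unions of Fatou--Bieberbach domains. In particular, they are Oka manifolds.
\end{corollary}

The proofs use no automorphisms of the quotient. We place a classical basin of attraction inside a thin tube $T$ around the curve $t\mapsto(t,t^d,\dots,t^{d^{n-1}})$. The differences of points on this curve form a complex surface, which is a small set when $n\geq3$. The main estimate shows that the difference set $T-T$ is small as well. An averaging argument then puts $\Gamma\setminus\{0\}$ in its complement. This last step follows the idea of the Minkowski--Hlawka theorem \cite{Hlawka}; Winkelmann \cite{Winkelmann} used a related averaging to prove tameness of sparse discrete sets.

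We do not settle the case $n=2$, which is the one stated in \cite{RR}. There the differences of points on the curve fill $\C^*\times\C$, and the method fails. We also do not claim that our domains are Runge in $(\C^*)^n$, and the question of the density property remains open.

\medskip

Other Oka complements in $(\C^*)^n$ were recently found by Du, Guo, Wang and Xie \cite{DGWX}.

\section{Proof of Theorems \ref{main} and \ref{lattice}}

Theorem \ref{main} follows from Theorem \ref{lattice}. Indeed, the group $\Gamma=2\pi i\Z^n$ has rank $n\leq2n-3$, and we may take $F=\exp\circ\,\Phi$, where $\exp$ acts on each coordinate.

We turn to Theorem \ref{lattice}. Put
\[
d=2n,\qquad \alpha=2+\frac{2(n-1)}{d}<3,
\]
and let $T$ be the open set of Definition \ref{tube} below. By Corollary \ref{inside} and Proposition \ref{difference} it has the following properties, for some constant $C$.
\begin{itemize}
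\item[(a)] There is an injective holomorphic map $\Phi_0:\C^n\to T$ with $\Phi_0(0)=0$ and constant Jacobian determinant.
\item[(b)] If $z\in T$ and $j<n$, then $|z_j|\leq C(1+|z_n|)^{1/d}$.
\item[(c)] For all $R\geq1$ we have $\Vol\{w\in T-T:|w|\leq R\}\leq CR^{\alpha}$.
\end{itemize}
Here $T-T=\{z-y:z,y\in T\}$, and $\Vol$ denotes Lebesgue measure. We look for a matrix $A$ and a large number $s$ such that $(sA)^{-1}T$ lies in $W(v,\delta)$ and has pairwise disjoint $\Gamma$-translates.

\medskip

Let $e_n=(0,\dots,0,1)$, and let $\mathcal U\Subset\mathrm{GL}_n(\C)$ be an open neighborhood of a matrix which maps $v$ to $e_n$. There is a constant $C_1$, which remains valid if $\mathcal U$ is shrunk, such that for $A\in\mathcal U$ and $z\in W(e_n,\delta')$ we have $|z|\leq C_1|A^{-1}z|$ and
\[
\dist(A^{-1}z,\C v)\leq|z_n|\,|A^{-1}e_n-v|+C_1\delta'(1+|z|).
\]
We may therefore fix $\mathcal U$ and $\delta'>0$ so small that $A^{-1}W(e_n,\delta')\subset W(v,\delta)$ for all $A\in\mathcal U$. If $s\geq1$, $z\in s^{-1}T$ and $j<n$, then (b) gives
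\[
|z_j|\leq Cs^{-1}(1+s|z_n|)^{1/d}\leq Cs^{1/d-1}(1+|z_n|).
\]
Hence for all large $s$ we have $s^{-1}T\subset W(e_n,\delta')$, and so
\begin{equation}\label{incone}
(sA)^{-1}T\subset W(v,\delta)\qquad\text{for all }A\in\mathcal U.
\end{equation}

For $\lambda\in\Gamma\setminus\{0\}$ consider the open set
\[
E_\lambda(s)=\{A\in\mathcal U:sA\lambda\in T-T\}\subset\C^{n^2}.
\]
Choose $k$ with $|\lambda_k|=|\lambda|$, and fix all columns of $A$ except the $k$-th one. As a function of this column, $sA\lambda$ is an affine map of $\C^n$ which multiplies volumes by $(s|\lambda|)^{2n}$. Since $\mathcal U$ is bounded, we have $|sA\lambda|\leq C_2s|\lambda|$ on $\mathcal U$. Since $\Gamma$ is discrete, $C_2s|\lambda|\geq1$ holds for all $\lambda\neq0$ once $s$ is large. Then (c) and Fubini's theorem give
\[
\Vol E_\lambda(s)\leq C_3(s|\lambda|)^{\alpha-2n},
\]
with $C_3$ independent of $s$ and $\lambda$. The series $\sum_{\lambda\neq0}|\lambda|^{\alpha-2n}$ converges, because
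\[
2n-\alpha>2n-3\geq\operatorname{rank}\Gamma .
\]
Thus $\sum_{\lambda\neq0}\Vol E_\lambda(s)\to0$ as $s\to\infty$. For large $s$ this sum is less than $\Vol\mathcal U$, and we can choose $A\in\mathcal U$ outside all the sets $E_\lambda(s)$.

For this choice, no two points of $(sA)^{-1}T$ differ by a nonzero element of $\Gamma$. We put $\Phi=(sA)^{-1}\circ\Phi_0\circ L$, where the linear automorphism $L$ is chosen to make the Jacobian determinant equal to one. By (a) and \eqref{incone}, this map has all the required properties.
$\hfill\square$

\medskip

It remains to construct $T$ and to prove (a), (b) and (c).

\begin{definition}\label{tube}
For integers $n,d\geq3$ we set
\[
T=\bigl\{z\in\C^n:|z_{j+1}-z_j^d|<\max(|z_1|,2)\ \text{ for }j=1,\dots,n-1\bigr\}.
\]
\end{definition}

Property (a) comes from the classical construction of Fatou--Bieberbach domains.

\begin{theorem}[Rosay and Rudin, {\cite[Theorem 9.1]{RR}}]\label{basin}
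Let $f$ be a holomorphic automorphism of $\C^n$ with $f(0)=0$. Suppose that the eigenvalues of $M=\mathrm d_0f$ satisfy $1>|\mu_1|\geq\dots\geq|\mu_n|$ and $|\mu_1|^2<|\mu_n|$. Then the maps $M^{-k}\circ f^k$ converge locally uniformly on the basin $\Omega=\{x:f^k(x)\to0\}$ to a biholomorphic map of $\Omega$ onto $\C^n$.
\end{theorem}

\begin{corollary}\label{inside}
There is an injective holomorphic map $\Phi_0:\C^n\to T$ with $\Phi_0(0)=0$ and Jacobian determinant one.
\end{corollary}

\begin{proof}
Consider the map
\[
f(x)=\Bigl(\frac{x_n}{2},\ \frac{x_1}{2}+x_2^2,\ \frac{x_2}{2}+x_3^2,\ \dots,\ \frac{x_{n-1}}{2}+x_n^2\Bigr).
\]
The coordinates $x_n,x_{n-1},\dots,x_1$ can be recovered, in this order, as polynomials in the components of $f(x)$. So $f$ is a polynomial automorphism, and its Jacobian determinant is constant. All eigenvalues of $M=\mathrm d_0f$ have modulus $1/2$. Theorem \ref{basin} gives a biholomorphic map $\Psi:\Omega\to\C^n$ from the basin of $0$. It fixes $0$ and has Jacobian determinant one, since the same is true of each $M^{-k}\circ f^k$.

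Write $x'=(x_2,\dots,x_n)$, and suppose that $|x'|\geq\max(|x_1|,2)$. Choosing $j\geq2$ with $|x_j|=|x'|$, we obtain
\[
|f(x)'|\geq|x_j|^2-\tfrac12|x_{j-1}|\geq\tfrac32|x'|,\qquad|f_1(x)|\leq\tfrac12|x'|.
\]
Thus $f(x)$ satisfies the same inequality as $x$, and the orbit of $x$ tends to infinity. This proves that
\[
\Omega\subset H:=\{x\in\C^n:|x'|<\max(|x_1|,2)\}.
\]
Finally, the equations $z_1=x_1$ and $z_{j+1}=z_j^d+x_{j+1}$ define a polynomial automorphism $z=\Theta(x)$. It fixes $0$, has Jacobian determinant one, and maps $H$ onto $T$. We take $\Phi_0=\Theta\circ\Psi^{-1}$.
\end{proof}

In the rest of this section, the constants implied by $\lesssim$ and $O(\cdot)$ depend only on $n$ and $d$.

\begin{lemma}\label{roots}
Let $a,b,\zeta\in\C$ with $|\zeta|=1$. Then there is $\xi$ with $\xi^d=\zeta$ such that
\[
|b-\xi a|^d\lesssim|b-\xi a|\max(|a|,|b|)^{d-1}\lesssim|b^d-\zeta a^d|.
\]
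\end{lemma}

\begin{proof}
The first inequality holds for all $\xi$ of modulus one. For the second, write $b^d-\zeta a^d=\prod_{\xi^d=\zeta}(b-\xi a)$, and choose $\xi$ so that $|b-\xi a|$ is minimal. For any other root $\xi'$ we have
\[
(b-\xi a)-(b-\xi'a)=(\xi'-\xi)a,\qquad \xi'(b-\xi a)-\xi(b-\xi'a)=(\xi'-\xi)b .
\]
Hence $2|b-\xi'a|\geq|\xi'-\xi|\max(|a|,|b|)$, and $|\xi'-\xi|\geq2\sin(\pi/d)$.
\end{proof}

\begin{proposition}\label{difference}
Let $n,d\geq3$. Every $z\in T$ satisfies
\begin{equation}\label{lower}
|z_i|\lesssim(1+|z_j|)^{1/d}\qquad\text{for }1\leq i<j\leq n,
\end{equation}
and for all $R\geq1$ we have
\[
\Vol\{w\in T-T:|w|\leq R\}\lesssim R^{2+2(n-1)/d}.
\]
\end{proposition}

\begin{proof}
The set $T\cap\{|z_1|\leq2\}$ is bounded. Suppose that $z\in T$ and $|z_1|\geq2$. If $|z_j|\geq|z_1|$, then $|z_{j+1}-z_j^d|<|z_j|\leq\frac14|z_j|^d$. Induction on $j$ therefore gives
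\begin{equation}\label{growth}
|z_{j+1}|\geq\tfrac12|z_j|^d\geq|z_j|\qquad\text{for }j=1,\dots,n-1,\text{ if }|z_1|\geq2 .
\end{equation}
These two facts prove \eqref{lower}.

Now fix $R\geq1$ and put $r=R^{1/d}$. We shall cover $\{w\in T-T:|w|\leq R\}$ by a bounded number of sets, each of volume $O(R^2r^{2n-2})$.

Let $w=z-y$, where $z,y\in T$ and $|w|\leq R$. Up to replacing $w$ by $-w$, we may assume that $|y_1|\leq|z_1|$. Put $\rho=\max(|z_1|,2)$. By the definition of $T$,
\begin{equation}\label{recursion}
|z_{j+1}-z_j^d|<\rho,\qquad|y_{j+1}-y_j^d|<\rho\qquad\text{for }j=1,\dots,n-1 .
\end{equation}
Hence $|y_j^d-z_j^d|\leq R+2\rho$. Lemma \ref{roots} provides $d$-th roots of unity $\zeta_1,\dots,\zeta_{n-1}$ with
\begin{equation}\label{branch}
|y_j-\zeta_jz_j|^d\lesssim R+\rho,\qquad|y_j-\zeta_jz_j|\,|z_j|^{d-1}\lesssim R+\rho .
\end{equation}
If $\rho\leq2R$, the first inequality gives $|y_j-\zeta_jz_j|\lesssim r$. If $\rho>2R$, then $\rho=|z_1|\leq|z_j|$ by \eqref{growth}, and the second inequality gives $|y_j-\zeta_jz_j|\lesssim\rho^{2-d}\leq1$. In both cases
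\begin{equation}\label{coarse}
y_j=\zeta_jz_j+O(r),\qquad w_j=(1-\zeta_j)z_j+O(r)\qquad\text{for }j=1,\dots,n-1 .
\end{equation}

If all $\zeta_j$ are equal to $1$, then $w$ lies in a polydisc of the form
\begin{equation}\label{box}
|w_j|\lesssim r\quad(j<n),\qquad|w_n|\leq R,
\end{equation}
whose volume is $O(R^2r^{2n-2})$. Otherwise let $m\leq n-1$ be the largest index with $\zeta_m\neq1$. From \eqref{coarse} and $|w_m|\leq R$ we get $|z_m|\lesssim R$. By \eqref{lower} it follows that $|z_j|\lesssim r$ for $j<m$. Using \eqref{coarse} again, we find that
\begin{equation}\label{others}
|w_j|\lesssim r\qquad\text{for all }j\notin\{m,n\}.
\end{equation}
The coordinate $w_m$ may be as large as $R$. There are two cases.

\emph{Case 1: $m\geq2$.} We show that $w_m$ is almost determined by $w_{m-1}$. Put $a=z_{m-1}$ and $b=y_{m-1}$. Since $m\geq2$, we have $\rho\lesssim r$. So \eqref{recursion} gives $z_m=a^d+O(r)$ and $y_m=b^d+O(r)$. Together with \eqref{coarse} this yields
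\begin{equation}\label{ab}
b^d-\zeta_ma^d=O(r),\qquad w_m=(1-\zeta_m)a^d+O(r).
\end{equation}
By Lemma \ref{roots} there is $\xi$ with $\xi^d=\zeta_m$ and
\[
|b-\xi a|\max(|a|,|b|)^{d-1}\lesssim r .
\]
Note that $\xi\neq1$ and $\xi^{d^2}=1$. The numbers $w_{m-1}=a-b$ and $(1-\xi)a$ have modulus at most $2\max(|a|,|b|)$, and their distance is $|b-\xi a|$. Therefore
\[
\bigl|w_{m-1}^d-(1-\xi)^da^d\bigr|\leq d\,|b-\xi a|\bigl(2\max(|a|,|b|)\bigr)^{d-1}\lesssim r .
\]
Comparing with \eqref{ab}, we obtain
\begin{equation}\label{relation}
\Bigl|w_m-\frac{1-\xi^d}{(1-\xi)^d}\,w_{m-1}^d\Bigr|\lesssim r .
\end{equation}
There are fewer than $nd^2$ pairs $(m,\xi)$. For each of them, the set defined by \eqref{others}, \eqref{relation} and $|w_n|\leq R$ has volume $O(R^2r^{2n-2})$, as one sees by integrating first in $w_m$.

\emph{Case 2: $m=1$.} Here $\rho\lesssim R$. If $|z_1|\leq2r$, then $|w_1|\lesssim r$ and $w$ lies in a polydisc of the form \eqref{box}. If $|z_1|>2r$, then $|z_2|\geq R$ by \eqref{growth}. Since $n\geq3$, the root $\zeta_2$ is defined, and $\zeta_2=1$ by the choice of $m$. The second inequality in \eqref{branch} now gives
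\[
|w_2|\lesssim R^{2-d}\leq R^{-1}.
\]
Hence $w$ lies in a polydisc of the form
\[
|w_1|\leq R,\qquad|w_2|\lesssim R^{-1},\qquad|w_j|\lesssim r\quad(3\leq j<n),\qquad|w_n|\leq R .
\]
Its volume is $O(R^2r^{2n-6})$. This completes the proof.
\end{proof}

\section{Proof of Corollary \ref{ball}}

Let $X$ be either of the two manifolds. Fix $x\in X$ and choose $p\in\C^n$ with $\exp p=x$. It suffices to find $v\neq0$ and $\delta>0$ such that
\[
\exp\bigl(p+W(v,\delta)\bigr)\subset X .
\]
Theorem \ref{lattice} with $\Gamma=2\pi i\Z^n$ then gives the Fatou--Bieberbach domain $\exp(p+\Phi(\C^n))\subset X$, which contains $x$. In particular $X$ is strongly dominable, and hence Oka by \cite[Theorem 1.4]{ADGWX}.

Write $\Log z=(\log|z_1|,\dots,\log|z_n|)$. For a closed set $S\subset(\C^*)^n$, let $\Sigma(S)\subset\R^n$ be the set of limits of sequences $y_k/|y_k|$ with $y_k\in\Log S$ and $|y_k|\to\infty$. We say that $v\in\C^n$ is \emph{admissible} for $S$ if
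\begin{itemize}
\item[(i)] $\re v$ and $\im v$ span a two-dimensional subspace $\Pi_v\subset\R^n$,
\item[(ii)] $\Pi_v\cap\Sigma(S)=\emptyset$, and
\item[(iii)] $\exp(p+\C v)\cap S=\emptyset$.
\end{itemize}
Condition (i) means that $\re:\C v\to\Pi_v$ is an isomorphism.

If $v$ is admissible for $S$, then $\exp(p+W(v,\delta))$ misses $S$ for small $\delta$. Indeed, suppose that $z_k\in W(v,1/k)$ and $\exp(p+z_k)\in S$ for all $k$. A finite limit point of $(z_k)$ would lie on $\C v$ and contradict (iii). So $|z_k|\to\infty$, and a subsequence of $z_k/|z_k|$ converges to a nonzero vector in $\C v$. By (i) its real part is a nonzero vector in $\Pi_v$. Since $\Log\exp(p+z_k)=\re p+\re z_k$, this contradicts (ii). Thus we only need a vector which is admissible for $Z$ in the first case, and for both $Z$ and $S_0=\overline{\B^n}\cap(\C^*)^n$ in the second.

Almost every $v$ is admissible for $Z$. By Bergman's theorem \cite{Bergman}, $\Sigma(Z)$ is contained in a finite union of real linear subspaces of dimension at most $\dim_\C Z\leq n-2$. So (i) and (ii) hold for almost every $v$. The nonzero vectors which violate (iii) lie in the image of $\C\times\exp^{-1}(Z)$ under the map $(t,z)\mapsto t(z-p)$. This image has measure zero, since the source is an analytic set of dimension at most $n-1$.

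Suppose now that $x\notin\overline{\B^n}$. We show that a nonempty open set of vectors is admissible for $S_0$. Put $a_j=|x_j|^2>0$, so that $\sum a_j>1$. Since $n\geq3$, there is a vector $v$ which satisfies (i) and $\sum a_jv_j=0$. Then $\sum a_jy_j=0$ for all $y\in\Pi_v$. The set $\Sigma(S_0)$ consists of nonzero vectors with nonpositive coordinates, so (ii) holds. For $y\in\Pi_v$ we have
\[
\sum_ja_je^{2y_j}\geq\sum_ja_j(1+2y_j)=\sum_ja_j>1,
\]
which is (iii). Conditions (i) and (ii) are open in $v$, because $\Sigma(S_0)$ is compact. Condition (iii) also holds for all $v'$ near $v$, since $\C v'\subset W(v,\delta)$ for such $v'$, with $\delta$ as above. This open set of vectors contains one which is admissible for $Z$, and the proof is complete.
$\hfill\square$

\end{document}
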